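\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Critical Mass Blowup for Hartree NLS]{On the Classification of Critical Mass Blowup for $L^2$-critical Hartree NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

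\begin{abstract}
We study the equation
$$i\partial_t u=-\Delta u-(\Phi*|u|^2)u\quad\mbox{in }\R^4,\qquad \Phi(x)=\phi(|x|^k)|x|^{-2},\quad\phi(0)=1.$$
Krieger, Lenzmann and Rapha\"el constructed a critical mass blowup solution for large $k$ and left its uniqueness open. For smooth $\phi$ and every $k>0$, we determine all $H^1$ solutions of critical mass that blow up in finite time. No symmetry, decay or rate is assumed. The possible energies form an explicit set, and each belongs to exactly one solution up to symmetries. The blowup rate is $|t|^{-1}$ or, if $\phi'(0)\neq0$, possibly $|t|^{-2/(4-k)}$. Every exponent larger than $1/2$ occurs for some kernel. One derivative of $\phi$ suffices for the construction and, if $k\ge2$, for the uniqueness of the constructed solutions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper is about singularity formation for the Hartree equation
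\begin{equation}\label{nls}\tag{NLS$_\Phi$}
i\partial_tu+\Delta u+(\Phi*|u|^2)u=0,\qquad x\in\R^4,
\end{equation}
with a real radial kernel $\Phi=|x|^{-2}+W$, where $W$ is less singular than $|x|^{-2}$. Write $[W]_u=\iint W(x-y)|u(x)|^2|u(y)|^2$. For the kernels below, the Cauchy problem is locally well-posed in $H^1$ and in $\Sigma=H^1\cap L^2(|x|^2dx)$; see \cite{Caz}. The flow conserves the mass $\|u\|_2^2$, the momentum $\im\int\bar u\nabla u$, and the energy
$$E(u)=E_0(u)-\tfrac14[W]_u,\qquad E_0(u)=\tfrac12\|\nabla u\|_2^2-\tfrac14[|x|^{-2}]_u .$$
Let $Q$ be the unique positive radial $H^1$ solution of $\Delta Q+(|x|^{-2}*Q^2)Q=Q$, see \cite[Theorem 3]{KLR}, and put $M=\|Q\|_2^2$ and $I_Q=\|xQ\|_2^2$. The sharp inequality
\begin{equation}\label{GN}
E_0(u)\ge\tfrac12\|\nabla u\|_2^2\big(1-\|u\|_2^2/M\big)
\end{equation}
shows that solutions of mass less than $M$ are global.

When $W=0$, the pseudo-conformal image of $e^{it}Q$ has mass $M$ and blows up at the rate $|t|^{-1}$. Miao, Xu and Zhao \cite{MXZ} proved that, up to symmetries, it is the only $H^1$ solution of mass $M$ that blows up in finite time. This is the analogue of Merle's theorem \cite{Merle} for the local NLS; see \cite{MMZ,GY} for $L^2$ data and other dimensions. These proofs use the pseudo-conformal symmetry, which the perturbation $W$ destroys.

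Krieger, Lenzmann and Rapha\"el \cite[Theorem 1]{KLR} considered the kernels
\begin{equation}\label{KLRkernel}
\Phi(x)=\frac{\phi(|x|^k)}{|x|^2},\qquad \phi(0)=1,\qquad|\phi(r)|+\la r\ra|\phi'(r)|\le C .
\end{equation}
For $k$ sufficiently large they constructed a solution of mass $M$ with $\|\nabla u(t)\|_2\sim|t|^{-1}$. They listed its uniqueness in $H^1$ as an open problem.

For local equations without conformal symmetry, the basic existence and uniqueness theorem is due to Rapha\"el and Szeftel \cite{RS}. Other constructions in inhomogeneous media are in \cite{BCD} and, for a Hartree equation, in \cite{CS}. Le Coz, Martel and Rapha\"el \cite{LMR} found that a focusing subcritical power changes the minimal blowup rate, and Matsui \cite{Mat} studied the local NLS perturbed by a Hartree term. Uniqueness for a double power equation is the subject of the recent preprint \cite{DP}.

\subsection{Statement of Main Results}

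Adding a constant $c_0$ to $\Phi$ multiplies a solution of mass $M$ by $e^{ic_0Mt}$ and lowers its energy by $c_0M^2/4$. We may therefore work modulo constants. Given $k>0$, we assume that $W$ is locally Lipschitz away from the origin and that
\begin{equation}\label{Hk}\tag{H$_k$}
|W(x)|+|x||\nabla W(x)|\le C\min(|x|,1)^{k-2},\qquad a:=\lim_{x\to0}|x|^{2-k}W(x)\ \mbox{ exists.}
\end{equation}
If $k=2$, we always subtract a constant so that $a=0$. All kernels \eqref{KLRkernel} are of this type, with $a=\phi'(0)$ when $k\ne2$.

We call $E\in\R$ \emph{admissible} in the following two cases, and attach to it two positive numbers $\sigma$ and $\omega$.
\begin{enumerate}
\item[(A)] $k\ge2$ and $E>0$. Then $\sigma=2$ and $\omega=E$.
\item[(B)] $a>0$, and either $k<2$, or $2<k<4$ and $E=0$. Then $\sigma=k$ and $\omega=a\Gamma_k/4$, where $\Gamma_k=[|x|^{k-2}]_Q$.
\end{enumerate}
In both cases we put $\beta=(8\omega/I_Q)^{1/2}$.

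\begin{theorem}{\bf (Existence for all $k>0$).}\label{th1}
Assume \eqref{Hk} and let $E$ be admissible. Then \eqref{nls} has a radial solution $S_E\in C([t_0,0);\Sigma)$, for some $t_0<0$, with mass $M$, energy $E$, and
$$\|\nabla S_E(t)\|_2=(1+o(1))\,\|\nabla Q\|_2\Big(\frac{4-\sigma}2\,\beta|t|\Big)^{-\frac2{4-\sigma}}\qquad\mbox{as }t\nearrow0 .$$
\end{theorem}

A \emph{critical mass blowup solution} is a solution $u\in C([t_0,T);H^1)$ of mass $M$ with $T<\infty$ and $\|\nabla u(t)\|_2\to\infty$ as $t\nearrow T$. It is \emph{normalized} if $T=0$ and its momentum vanishes. A time translation and a Galilean boost always achieve this. For $k<2$ we shall use the symbol condition
\begin{equation}\label{S}\tag{S}
|\nabla^j\Phi(x)|\le C_j|x|^{-2-j}\qquad\mbox{for all }j\ge0 .
\end{equation}

\begin{theorem}{\bf (Classification in $H^1$).}\label{th2}
Assume \eqref{Hk}, and let $u$ be a normalized critical mass blowup solution with energy $E$. If $k<2$, assume either that $a<0$, or that $a>0$ and \eqref{S} holds. If $2\le k<4$, assume that $(a,E)\ne(0,0)$. Then $E$ is admissible, and
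$$u(t,x)=e^{i\gamma_0}S_E(t,x-x_0)\qquad\mbox{for some }\gamma_0\in\R,\ x_0\in\R^4 .$$
\end{theorem}

When $a=0$, the excluded cases depend on the next term in the expansion of $W$. For smooth $\phi$ no case is left over.

\begin{corollary}\label{cor}
Let $k>0$ and let $\Phi$ be given by \eqref{KLRkernel}, where $\phi\in C^\infty([0,\infty))$ and $|\phi^{(j)}(r)|\le C_j\la r\ra^{-j}$ for all $j$. Expand
$$\Phi(x)=|x|^{-2}+c_0+\sum_{0<jk<4,\ jk\ne2}a_j|x|^{jk-2}+O(|x|^2)\qquad\mbox{as }x\to0 .$$
Let $a|x|^{\kappa-2}$ be the first nonzero term of the sum, if there is one, and let $E_*=-c_0M^2/4$. The set of energies of normalized critical mass blowup solutions is
$$\begin{cases}\R&\mbox{if }\kappa<2,\ a>0,\\ \emptyset&\mbox{if }\kappa<2,\ a<0,\\ [E_*,\infty)&\mbox{if }2<\kappa<4,\ a>0,\\ (E_*,\infty)&\mbox{in all other cases.}\end{cases}$$
Each of these energies belongs to exactly one such solution, up to phase and translation. The rate is $|t|^{-2/(4-\kappa)}$ if $\kappa<2$ or $E=E_*$, and $|t|^{-1}$ otherwise.
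\end{corollary}

\begin{proof}
If $\kappa<2$, then (H$_\kappa$) and \eqref{S} hold. Otherwise $\Phi-c_0$ satisfies (H$_\kappa$), or (H$_4$) if the sum vanishes. Apply Theorems \ref{th1} and \ref{th2}.
\end{proof}

\noindent{\bf Comments on the results}

\smallskip
1. {\it Sharpness}: The conclusion of \cite[Theorem 1]{KLR} holds for all kernels \eqref{KLRkernel} if and only if $k\ge2$. Indeed, for $k<2$ and $\phi'(0)<0$ all $H^1$ solutions of mass $M$ are global. Theorem \ref{th2} answers the uniqueness question of \cite{KLR} under the hypotheses of that paper.

\smallskip
2. {\it Rates}: For $k<2$ the solutions $S_E$ are the counterparts of those in \cite{LMR,Mat}. For $2<k<4$ and $a>0$, the solution $S_0$ has minimal mass and blows up faster than the pseudo-conformal rate, by an arbitrarily large power as $k\nearrow4$.

\smallskip
3. {\it Method}: The general plan comes from \cite{RS}: one first finds the blowup law and then improves the convergence until uniqueness follows. The approximate solutions are modeled on \cite{RS,LMR}. In place of the energy--Morawetz functional of those papers, we use a conserved quadratic form of the linearized flow at the level of $L^2$.

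\smallskip
4. {\it The blowup point}: For $k<1$, the conservation laws do not bound the speed of the soliton, which a priori could reach infinity in finite time. We exclude this by a regularity estimate for the radiation along the path of the soliton. It draws on the incoming/outgoing decomposition of Enss \cite{Enss}, the two-sided Duhamel arguments of \cite{Tao,KTV}, and the induction on frequency of \cite{Dod}.

\smallskip
5. {\it What remains open}: Condition \eqref{S} is used only in that estimate. We do not prove uniqueness for $k<2$ and kernels that are merely Lipschitz. Blowup in infinite time is not considered.

\subsection*{Outline and Notation}
Sections \ref{sec2} and \ref{sec3} contain the proofs of Theorems \ref{th1} and \ref{th2}. Three ingredients are proved afterwards: the radiation estimate in Section \ref{sec4}, the quadratic form in Section \ref{sec5}, and the profiles in Section \ref{sec6}.

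We write $\|\cdot\|_p$ for the norm of $L^p(\R^4)$, and
$$\la f,g\ra=\re\int f\bar g,\qquad\Lambda=2+y\cdot\nabla,\qquad D(f)=\im\int\bar f\,x\cdot\nabla f,\qquad F(u)=(\Phi*|u|^2)u .$$
We put $\Sigma^2=H^2\cap L^2(|y|^4dy)$, and always abbreviate
$$\nu=\lambda^{\sigma/2}.$$
The symbol $o(1)$ refers to the limit $t\nearrow0$ or $\lambda\to0$. Since $E_0(e^{-i\alpha|x|^2}f)=E_0(f)-2\alpha D(f)+2\alpha^2\|xf\|_2^2$, inequality \eqref{GN} gives Banica's estimate \cite{Ban}:
\begin{equation}\label{Banica}
D(f)^2\le2E_0(f)\|xf\|_2^2\qquad\mbox{if }f\in\Sigma,\ \|f\|_2^2\le M .
\end{equation}

\section{Existence of critical mass blowup solutions}\label{sec2}

Throughout this section $E$ is admissible.

\subsection{Reformulation of the problem}
For $\bp=(\lambda,b,\gamma,z,\xi)\in(0,\infty)\times\R^2\times\R^8$ put
$$\cT_\bp v(x)=\lambda^{-2}e^{i\gamma+i\xi\cdot(x-z)-ib|y|^2/4}v(y),\qquad y=\frac{x-z}\lambda .$$
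These maps form a group of isometries of $L^2$. Let $W_\lambda=\lambda^2W(\lambda\,\cdot)$, $\Phi_\lambda=|y|^{-2}+W_\lambda$ and $ds/dt=\lambda^{-2}$. For any real function $\theta$, a computation shows that $u=\cT_{\bp(t)}v$ solves \eqref{nls} if and only if
\begin{equation}\label{veq}
iv_s+\Delta v-v+(\Phi_\lambda*|v|^2)v+\tfrac\theta4|y|^2v+\cM v=0 .
\end{equation}
Here $\cM$ is the symmetric operator
\begin{gather*}
\cM=-m_1(i\Lambda+\tfrac b2|y|^2)+\tfrac14m_2|y|^2-m_3-m_4\cdot(i\nabla+\tfrac b2y)-m_5\cdot y,\\
m=\Big(\frac{\lambda_s}\lambda+b,\ \ b_s+b^2-\theta,\ \ \gamma_s-1-\xi\cdot z_s+\lambda^2|\xi|^2,\ \ \frac{z_s}\lambda-2\lambda\xi,\ \ \lambda\xi_s\Big).
\end{gather*}
For $\lambda\le1$, hypothesis \eqref{Hk} gives
\begin{equation}\label{Wl}
|\Phi_\lambda|\lesssim1+|y|^{-2},\qquad|W_\lambda|\lesssim\nu^2(|y|^{-2}+|y|^2).
\end{equation}
We use the norm $\|f\|_Y=\|f\|_2+\|f\|_4+\sup_x\||\cdot-x|^{-1}f\|_2$. It depends only on $|f|$, and $\|f\|_Y\lesssim\|f\|_{H^1}$. By Cauchy--Schwarz, $|y|^{-2}*|fg|$ is bounded both by $\|f\|_Y\|g\|_Y$ and by $\|f\|_Y(|y|^{-2}*|g|^2)^{1/2}$. Hence
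\begin{equation}\label{tri}
\|(\Phi_\lambda*(f_1f_2))f_3\|_2\lesssim\|f_i\|_2\prod_{j\ne i}\|f_j\|_Y,\qquad i=1,2,3 .
\end{equation}

\subsection{Spectral structure of the linearized operator}
Let $Lw=L_+\re w+iL_-\im w$, where
$$L_-=-\Delta+1-|y|^{-2}*Q^2,\qquad L_+=L_--2Q\big(|y|^{-2}*(Q\,\cdot)\big).$$
Let $\rho$ be the radial Schwartz solution of $L_+\rho=-|y|^2Q$; see Section \ref{sec5}. We have
\begin{equation}\label{alg}
\begin{gathered}
L_-Q=0,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,\\
L_-(|y|^2Q)=-4\Lambda Q,\quad L_-(yQ)=-2\nabla Q,\\
\la Q,\Lambda Q\ra=0,\quad\la|y|^2Q,\Lambda Q\ra=2\la Q,\rho\ra=-I_Q,\quad\la y_jQ,\partial_lQ\ra=-\tfrac M2\delta_{jl}.
\end{gathered}
\end{equation}
Let $\cZ$ be the set of the twelve functions $Q$, $|y|^2Q$, $y_jQ$, $i\Lambda Q$, $i\rho$, $i\partial_jQ$. The next lemma is proved in Section \ref{sec5}.

\begin{lemma}\label{form}
There is a symmetric real-linear operator $K$, bounded from $L^2$ to $\Sigma^2$, such that $(1+K)(iQ)=0$ and
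$$\la iLw,(1+K)w\ra=0\qquad\mbox{for all }w\in H^1.$$
Moreover, $\fq(w)=\la(1+K)w,w\ra$ is nonnegative, and $\|w\|_2^2\lesssim\fq(w)+\sum_{\psi\in\cZ}\la w,\psi\ra^2$.
\end{lemma}

We use it as follows. Let $w\in C_s\Sigma\cap C^1_s\Sigma^*$ solve $iw_s-Lw+\mathcal Bw=g$. Here $\mathcal B:\Sigma\to\Sigma^*$ is complex-linear and symmetric, with $\|\mathcal B\|_{\Sigma^2\to L^2}\le\mu$. Then $\la i\mathcal Bw,w\ra=0$, and in the remaining terms $\mathcal B$ can be moved onto $Kw$ or $\psi$. So for $\psi\in\cZ$,
\begin{equation}\label{basic}
\begin{aligned}
|\partial_s\fq(w)|&\lesssim\mu\|w\|_2^2+\|g\|_2\|w\|_2,\\
|\partial_s\la w,\psi\ra-\la w,L(i\psi)\ra|&\lesssim\mu\|w\|_2+\|g\|_2 .
\end{aligned}
\end{equation}

\subsection{The approximate solution}
Consider smooth functions of $(\lambda,b)$ on the region $0<\lambda\ll1$, $|b|\le2\beta\nu$, whose values are scalars or radial Schwartz functions. We write $f\in\cO_n$ if $(\lambda\partial_\lambda)^j(\nu\partial_b)^lf=O(\nu^n)$ for all $j,l$ and in every seminorm. The following is proved in Section \ref{sec6}.

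\begin{prop}\label{profile}
For each $n\ge3$ there are $\cQ\in Q+\cO_2$ and a real scalar $\theta\in\cO_2$, both independent of $n$ modulo $\cO_3$, such that $\|\cQ\|_2^2=M$ and
$$\Psi:=i\cD\cQ+\Delta\cQ-\cQ+(\Phi_\lambda*|\cQ|^2)\cQ+\tfrac\theta4|y|^2\cQ\in\cO_n,\qquad\cD=-b\lambda\partial_\lambda+(\theta-b^2)\partial_b .$$
The energy $\cE(\lambda,b)=E(\cT_{(\lambda,b,0,0,0)}\cQ)$ satisfies $\lambda^2\cE\in\cO_2$, $\lambda^2\cD\cE=O(\nu^n)$, and
\begin{equation}\label{cE}
\lambda^2(\cE-E)=\tfrac18I_Q(b^2-\beta^2\nu^2)+o(\nu^2),\qquad\lambda^2\partial_b\cE=\tfrac14I_Qb+O(\nu^2).
\end{equation}
\end{prop}

The integer $n$ will be fixed large. A constant $C$ \emph{in an exponent} depends only on $\Phi$, $\sigma$ and $\omega$. Other constants, and the initial times, may depend on $n$ and $E$.

With $v=\cQ+w$, equation \eqref{veq} becomes
\begin{equation}\label{weq}
\mathcal Lw:=iw_s-Lw+(\mathcal V+\cM)w+\mathcal Rw=-\cN(w)-\Psi_m,
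\end{equation}
where
\begin{align*}
\mathcal V&=\tfrac\theta4|y|^2+\Phi_\lambda*|\cQ|^2-|y|^{-2}*Q^2,\\
\mathcal Rw&=2(\Phi_\lambda*\re(\bar\cQ w))\cQ-2(|y|^{-2}*\re(Qw))Q,\\
\cN(w)&=(\Phi_\lambda*|w|^2)(\cQ+w)+2(\Phi_\lambda*\re(\bar\cQ w))w,\\
\Psi_m&=\Psi+\cM\cQ+i(m_1\lambda\partial_\lambda+m_2\partial_b)\cQ .
\end{align*}
By \eqref{Wl} and \eqref{tri}, for small $\lambda$ and for $w,w'$ in the unit ball of $Y$,
\begin{equation}\label{pert}
\begin{gathered}
|\mathcal V|\lesssim\nu^2\la y\ra^2,\qquad\|\mathcal R\|_{L^2\to L^2}\lesssim\nu^2,\\
\|\cN(w)-\cN(w')\|_2\lesssim(\|w\|_Y+\|w'\|_Y)\|w-w'\|_2 .
\end{gathered}
\end{equation}
The constants in \eqref{pert} do not depend on $n$.

By \eqref{cE}, the set $\{\cE=E,\ \beta/2\le b/\nu\le2\beta\}$ is a smooth graph $b=B_E(\lambda)$, with $B_E=(\beta+o(1))\nu$ and $|\lambda B_E'|\lesssim\nu$. Since $\sigma<4$, we can define parameters by
\begin{equation}\label{traj}
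\int_0^{\lambda(t)}\frac{\mu\,d\mu}{B_E(\mu)}=|t|,\qquad b=B_E(\lambda),\qquad\gamma=s,\qquad z=\xi=0 .
\end{equation}
We set $U_E(t)=\cT_{\bp(t)}\cQ$. Then $\lambda_s/\lambda=-b$, and so
\begin{equation}\label{rate}
\lambda=(1+o(1))\Big(\frac{4-\sigma}2\beta|t|\Big)^{\frac2{4-\sigma}},\qquad\nu=\frac{2+o(1)}{\sigma\beta s}.
\end{equation}
Only $m_2$ is nonzero, and $0=\partial_s\cE=\cD\cE+m_2\partial_b\cE$ gives $m_2=O(s^{1-n})$. Hence $\Psi_m=O(s^{1-n})$ in every Schwartz seminorm. We use the parameters \eqref{traj} for the rest of this section.

\subsection{Estimates near the approximate solution}

\begin{lemma}\label{linear}
Let $n\ge6$, and let $w\in C_s\Sigma\cap C^1_s\Sigma^*$ solve $\mathcal Lw=f$ on $[s,s_1]$, with $s$ large. Then
$$\|w(s)\|_2\lesssim s_1^{C}\|w(s_1)\|_2+\int_s^{s_1}\tau^{C}\|f(\tau)\|_2\,d\tau .$$
\end{lemma}

\begin{proof}
By phase invariance, $\mathcal L(i\cQ)=i\Psi_m$. As $\mathcal L-i\partial_s$ is symmetric, this gives
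\begin{equation}\label{massmode}
|\partial_s\la w,\cQ\ra|\lesssim\|f\|_2+s^{-4}\|w\|_2 .
\end{equation}
Write $w=\alpha\,i\cQ+h$ with $\alpha\in\R$ and $\la h,i\rho\ra=0$, and put
\begin{align*}
Z^2={}&\fq(h)+\la h,|y|^2Q\ra^2+|\la h,yQ\ra|^2+s^2\la h,i\Lambda Q\ra^2+s^2|\la h,i\nabla Q\ra|^2\\
&+s^4\la w,\cQ\ra^2+s^{-2}\alpha^2 .
\end{align*}
We have $\la h,Q\ra=\la w,\cQ\ra+O(s^{-2}\|h\|_2)$. Lemma \ref{form} therefore gives
$$\|h\|_2\lesssim Z,\qquad|\la h,Q\ra|\lesssim s^{-2}Z,\qquad s^{-1}\|w\|_2\lesssim Z\lesssim s^2\|w\|_2 .$$
The equation for $h$ is
$$ih_s-Lh+(\mathcal V+\cM)h=\alpha_sQ+g,\qquad g=f-\mathcal Rh-i\alpha\Psi_m+\alpha_s(\cQ-Q).$$
Differentiating $\la h,i\rho\ra=0$ yields $|\alpha_s|\lesssim Z+\|f\|_2$. Thus $\|g\|_2\lesssim s^{-2}Z+\|f\|_2$.

The term $\alpha_sQ$ adds a multiple of $iQ$ to $h_s$. It affects neither $\fq(h)$ nor $\la h,\psi\ra$ for $\psi\in\cZ\setminus\{i\rho\}$. So \eqref{alg} and \eqref{basic} show that, up to errors $O(s^{-2}Z+\|f\|_2)$,
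\begin{gather*}
\partial_s\la h,i\Lambda Q\ra=0,\qquad\partial_s\la h,i\nabla Q\ra=0,\\
\partial_s\la h,|y|^2Q\ra=-4\la h,i\Lambda Q\ra,\qquad\partial_s\la h,yQ\ra=-2\la h,i\nabla Q\ra .
\end{gather*}
They also give $|\partial_s\fq(h)|\lesssim s^{-2}Z^2+\|f\|_2Z$. Together with \eqref{massmode}, we obtain
$$|\partial_sZ^2|\le Cs^{-1}Z^2+Cs^2\|f\|_2Z$$
with $C$ independent of $n$. Gronwall's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{grad}
Let $u=U_E+e=\cT_\bp(\cQ+w)$ be an $H^1$ solution on $[t_0,t_1)$, where $t_1\le0$. Suppose that $\|e(t)\|_2\to0$ as $t\to t_1$, that $\|w\|_Y\lesssim s^{-1}$, and that $\|e\|_2\lesssim s^{-l}$ with $l\le n-1$ large. Then $\|\nabla e\|_2\lesssim s^{C-l}$, uniformly in $t_1$.
\end{lemma}

\begin{proof}
We have
$$i\partial_te+\Delta e+(\Phi*|u|^2)e=-G,\qquad G=\big(\Phi*(|u|^2-|U_E|^2)\big)U_E+\lambda^{-2}\cT_\bp\Psi_m .$$
The quantities $\lambda^{-1}$, $\|e\|_4$ and $\|U_E\|_{W^{1,1}\cap W^{1,\infty}}$ are $O(s^C)$. So $|u|^2-|U_E|^2$ is $O(s^{C-l})$ in $L^1\cap L^{4/3}$. Since $|\nabla\Phi|\lesssim1+|x|^{-3}$, the Hardy--Littlewood--Sobolev inequality gives
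$$\|\nabla G\|_2+\|\nabla\Phi*(\bar U_Ee)\|_{L^4+L^\infty}\lesssim s^{C-l},\qquad\|\nabla\Phi*|U_E|^2\|_\infty\lesssim s^C .$$
Let $\delta_hf=f(\cdot+h)-f$. Using \eqref{tri} for the term $(\Phi*\delta_h|e|^2)e$, we get
$$\big|\partial_t\|\delta_he\|_2\big|\le\|(\Phi*\delta_h|u|^2)e\|_2+\|\delta_hG\|_2\lesssim\lambda^{-2}s^{-2}\|\delta_he\|_2+|h|s^{C-l}.$$
Now $\int\lambda^{-2}s^{-2}dt=\int s^{-2}ds<\infty$. Integrate backwards from $t_1$, divide by $|h|$, and let $h\to0$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{th1}}

\begin{prop}\label{exist}
For $n$ large, exactly one solution $S_E\in C_t\Sigma$ satisfies
\begin{equation}\label{close}
\|S_E(t)-U_E(t)\|_{H^1}\le s^{-n/2}\qquad\mbox{for all $t<0$ near }0 .
\end{equation}
\end{prop}

\begin{proof}
Suppose that two solutions $u=\cT_\bp(\cQ+w)$ and $u'=\cT_\bp(\cQ+w')$ obey the bound \eqref{close} on $[s,s_1]$. Then $\|w\|_Y+\|w'\|_Y\lesssim s^{-n/2}$ there. Lemma \ref{linear}, \eqref{pert} and Gronwall's lemma give
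\begin{equation}\label{diff}
\|(w-w')(s)\|_2\lesssim s_1^C\|(w-w')(s_1)\|_2\lesssim s_1^{C-n/2}.
\end{equation}
Letting $s_1\to\infty$ proves uniqueness.

For existence, let $t_j\nearrow0$ and let $u_j$ be the solution with $u_j(t_j)=U_E(t_j)$. On any interval $[t,t_j]$ where $u_j$ obeys \eqref{close}, the right side of \eqref{weq} is $O(s^{1-n})$ in $L^2$. Lemmas \ref{linear} and \ref{grad} then give $\|u_j-U_E\|_{H^1}\lesssim s^{C-n}$, which improves \eqref{close}. So \eqref{close} holds for $u_j$ on $[t_0,t_j]$, with $t_0$ independent of $j$. By \eqref{Banica},
$$\big|\partial_t\|xu_j\|_2\big|\le(8E_0(u_j))^{1/2}\lesssim\nu/\lambda\lesssim|\lambda_t|,$$
so $\|xu_j\|_2$ is bounded. By \eqref{diff}, $u_j$ converges in $C_{\rm loc}([t_0,0);L^2)$. By \eqref{tri}, $F$ is Lipschitz in $L^2$ on bounded subsets of $H^1$. Hence the limit coincides with the $\Sigma$ solution that has the same value at $t_0$, and it satisfies \eqref{close}.
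\end{proof}

The solution $S_E$ is radial, because $U_E$ is. Since $U_E(t)$ has mass $M$ and energy $E$ for all $t$, so does $S_E$, by \eqref{close} and the conservation laws. Finally $\lambda\|\nabla U_E\|_2\to\|\nabla Q\|_2$, and \eqref{rate} gives the rate. This proves Theorem \ref{th1}. $\blacksquare$

\section{Classification of critical mass blowup solutions}\label{sec3}

Let $u$ be as in Theorem \ref{th2}. We work at times close to $0$ and write $E_0=E_0(u(t))\ge0$.

\subsection{Decomposition of the solution}
We use the following stability estimate \cite[Corollary 1.5]{GY}: if $\|f\|_2^2=M$ and $\lambda=\|\nabla Q\|_2/\|\nabla f\|_2$, then
\begin{equation}\label{stab}
\inf_{\gamma,z}\|\lambda^2e^{-i\gamma}f(\lambda\cdot+z)-Q\|_{H^1}^2\lesssim\lambda^2E_0(f).
\end{equation}
We need it only when the right side is small. In that case it is the usual consequence of the compactness of minimizing sequences for \eqref{GN} and of the coercivity \eqref{coer}.

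For every $\eta>0$ we have $|W|\le\eta|x|^{-2}+C_\eta$. So conservation of energy gives $E_0=o(\|\nabla u\|_2^2)$. By \eqref{stab} and the implicit function theorem, there are $C^1$ functions $\lambda\to0$, $\gamma$, $z$ such that
$$u=R+\eps,\qquad R=\lambda^{-2}e^{i\gamma}Q\Big(\frac{x-z}\lambda\Big),$$
where the rescaled remainder is orthogonal to $|y|^2Q$, $yQ$ and $i\rho$. Differentiating these conditions and using \eqref{veq} with $b=\theta=0$, $\xi=0$, we find
\begin{equation}\label{mod}
\begin{gathered}
\|\eps\|_2+\lambda\|\nabla\eps\|_2\lesssim\lambda\sqrt{E_0},\\
|\lambda\lambda_t|+|\lambda z_t|+|\lambda^2\gamma_t-1|\lesssim\lambda\sqrt{E_0}+\lambda^{\min(k,2)}.
\end{gathered}
\end{equation}
For $k<4$ we claim that
\begin{equation}\label{Wasy}
\begin{aligned}
{}[W]_u&=(a\Gamma_k+o(1))\lambda^{k-2}+O(\|\eps\|_2^2),\\
[x\cdot\nabla W]_u&=((k-2)a\Gamma_k+o(1))\lambda^{k-2}+O(\|\eps\|_2^2).
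\end{aligned}
\end{equation}
Indeed, $\lambda^{-k}W_\lambda\to a|y|^{k-2}$ pointwise, and $\lambda^{-k}(|W_\lambda|+|y||\nabla W_\lambda|)\lesssim1+|y|^{k-2}$. With $R$ in place of $u$, the claim follows by dominated convergence, after an integration by parts in the second line. The other terms are $o(\lambda^{k-2})$ by \eqref{mod}, Hardy's inequality and the decay of $Q$, except for those containing $|\eps|^2$ when $k>2$. These are $O(\|\eps\|_2^2)$, since both kernels are then bounded. If $k\ge4$, we use \eqref{Wasy} with $k=3$ and $a=0$.

Insert \eqref{Wasy} into $E_0=E+\frac14[W]_u$, and absorb $\|\eps\|_2^2\lesssim\lambda^2E_0$ on the left. Since $E_0\ge0$, three cases are impossible: $k<2$ with $a<0$; $k\ge2$ with $E<0$; and $2<k<4$ with $E=0$ and $a<0$. So either $k\ge4$ and $E=0$, or $E$ is admissible. If $k\ge2$, then $E_0$ is bounded. If $E$ is admissible, then
\begin{equation}\label{E0}
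E_0=(\omega+o(1))\lambda^{\sigma-2},\qquad[x\cdot\nabla W]_u=(4(\sigma-2)+o(1))E_0 .
\end{equation}

For $k<2$ we need the following estimate, proved in Section \ref{sec4}.

\begin{prop}\label{rad}
Let $\sigma=k<2$, assume \eqref{S}, and put $c=\sigma/100$. Then $z(t)$ is bounded. Moreover, for all $t$ near $0$, all large $N_*$ and all $\varrho\ge N_*^{c-1}$,
$$\|\nabla u(t)\|_{L^2(|x-z(t)|\ge2\varrho)}\lesssim N_*\|u(t)\|_{L^2(|x-z(t)|\ge\varrho)}+1+N_*^{2c-\sigma/2}|t|^{-1/2}.$$
\end{prop}

\subsection{Finite variance}

\begin{lemma}\label{var}
We have $u\in C_t\Sigma$. After a translation, $I(t)=\|xu(t)\|_2^2$ satisfies
\begin{equation}\label{Ibasic}
I\to0,\qquad I\ge(1-o(1))I_Q\lambda^2,\qquad|z|\lesssim\|\eps\|_2\sqrt I .
\end{equation}
\end{lemma}

\begin{proof}
Since the momentum vanishes, every $\varphi\in C_c^\infty(\R^4;\R^4)$ satisfies
\begin{equation}\label{center}
\frac d{dt}\int\varphi|u|^2=2\im\int\bar u\,(\nabla\varphi-{\rm Id})\nabla u .
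\end{equation}
Let $k\ge2$, so that $\eps$ is bounded in $H^1$. Take $\varphi=\varphi_0(\cdot-z(t_0))$, where $\varphi_0(y)=y$ for $|y|\le4$. As long as $|z(t)-z(t_0)|\le1$, the right side of \eqref{center} is $O(1)$, and $\int\varphi|u|^2=M(z(t)-z(t_0))+o(1)$. Choosing $t_0$ near $0$, we see that $z$ is bounded. For $k<2$ we use Proposition \ref{rad} with $N_*$ fixed. In both cases there is $r>\sup|z|$ such that $\|\nabla u\|_{L^2(|x|\ge r)}\lesssim|t|^{-1/2}$.

For any $r>\limsup_{t\to0}|z(t)|$ we have
\begin{equation}\label{tail}
\|(|x|-r)_+u(t)\|_2\le2\int_t^0\|\nabla u(t')\|_{L^2(|x|\ge r)}dt' .
\end{equation}
To see this, let $\vartheta=\min((|x|-r)_+,j)$. Then $|\partial_t\|\vartheta u\|_2|\le2\|\nabla u\|_{L^2(|x|\ge r)}$ and $\|\vartheta u(t)\|_2\to0$ as $t\nearrow0$. Integrate and let $j\to\infty$.

It follows that $u(t)\in\Sigma$ and $\|(x-z)u\|_2\to0$. The center of mass is constant, and we move it to the origin. Then $I\le\|(x-z)u\|_2^2\to0$. The lower bound for $I$ is Fatou's lemma after rescaling. Finally,
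$$M|z|=\Big|\int(x-z)(|u|^2-|R|^2)\Big|\lesssim\|\eps\|_2(\sqrt I+|z|+\lambda),$$
which gives the last claim.
\end{proof}

The virial identity and \eqref{Banica} now read
\begin{equation}\label{virial}
I'=4D(u),\qquad I''=16E_0+2[x\cdot\nabla W]_u,\qquad|(\sqrt I)'|\le\sqrt{8E_0}.
\end{equation}
If $k\ge4$ and $E=0$, then $|W|\lesssim|x|^2$ gives $E_0=\frac14[W]_u\lesssim I$. Hence $|I'|\lesssim I$, which contradicts $I\to0$. So \emph{$E$ is admissible}. By \eqref{mod} and \eqref{E0},
\begin{equation}\label{Ipp}
\|\eps\|_2+\lambda\|\nabla\eps\|_2\lesssim\nu,\qquad I''=(8\sigma+o(1))E_0>0 .
\end{equation}
In particular $I$ is decreasing.

\subsection{The blowup law}
We next show that the soliton carries all of the variance.

\begin{lemma}\label{sat}
We have $I=(1+o(1))I_Q\lambda^2$.
\end{lemma}

\begin{proof}
Only the upper bound is needed. By \eqref{Ibasic} and \eqref{Ipp}, for every $r>0$,
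\begin{equation}\label{split}
(1-o(1))\sqrt I\le\sqrt{I_Q}\,\lambda+Cr\nu+\|(|x|-r)_+u\|_2 .
\end{equation}

{\it Case $\sigma<2$.} Fix $t$ and let $\bar\lambda=\sup_{[t,0)}\lambda$. From \eqref{Ibasic}, \eqref{Ipp} and \eqref{mod}, respectively,
$$\bar\lambda\lesssim\sqrt{I(t)},\qquad|t|\bar\lambda^{\sigma/2-1}\lesssim\sqrt{I(t)},\qquad\bar\lambda^{2-\sigma/2}\lesssim|t| .$$
Take $N_*=\bar\lambda^{c-1}$, $\varrho=\bar\lambda^{1-2c}$ and $r=3\varrho+\sup_{[t,0)}|z|$. Then $r\lesssim\bar\lambda^{-2c}\sqrt{I(t)}$, so $r\nu=o(\sqrt I)$. On $[t,0)$ we have $\|u\|_{L^2(|x-z|\ge\varrho)}\lesssim\bar\lambda^{\sigma/2}$. Proposition \ref{rad} and \eqref{tail} give
\begin{align*}
\|(|x|-r)_+u(t)\|_2&\lesssim|t|(\bar\lambda^{\sigma/2-1+c}+1)+|t|^{1/2}\bar\lambda^{\sigma/2-3c}\\
&\lesssim|t|\bar\lambda^{\sigma/2-1}\big(\bar\lambda^c+\bar\lambda^{1-\sigma/2}+\bar\lambda^{\sigma/4-3c}\big)=o(\sqrt I).
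\end{align*}
Now apply \eqref{split}.

\smallskip
For $\sigma\ge2$ we use an exterior virial identity. Let $\psi$ be smooth, vanish for $|x|\le1$, and have bounded derivatives of orders two to four. Then
\begin{equation}\label{extvir}
\frac{d^2}{dt^2}\int\psi|u|^2=4\int\nabla^2\psi(\nabla u,\nabla\bar u)+O(\nu^2).
\end{equation}
Indeed, the omitted terms are
$$-\int\Delta^2\psi\,|u|^2+\iint(\nabla\psi(x)-\nabla\psi(y))\cdot\nabla\Phi(x-y)|u(x)|^2|u(y)|^2 .$$
They are bounded by $C\int_{|x|\ge1}|u|^2(1+|\cdot|^{-2}*|u|^2)$. This is $O(\nu^2)$, because $z\to0$ and $\|\nabla\eps\|_2\lesssim1$.

\smallskip
{\it Case $\sigma=2$.} By \eqref{virial} and \eqref{Ipp}, $I=(8\omega+o(1))t^2$, so $\nu=\lambda\lesssim|t|$. Let $\vartheta_0$ be a smooth convex function with $\vartheta_0(\tau)=\tau_+$ for $|\tau|\ge1$. For $r\ge2$ put
$$\vartheta=\vartheta_0(|x|-r)\ge(|x|-r)_+,\qquad V=\|\vartheta u\|_2^2,\qquad V_1=\|\nabla\vartheta\cdot\nabla u\|_2^2 .$$
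Then $V'^2\le16VV_1$. Since $\nabla^2(\vartheta^2)\ge2\nabla\vartheta\otimes\nabla\vartheta$, \eqref{extvir} gives $V''\ge8V_1-At^2$ with $A>0$ independent of $r$. Let $\ell=(V+At^4)^{1/2}$. By Cauchy--Schwarz, $\ell'^2\le4V_1+4At^2$, and hence
$$2\ell\ell''=V''+12At^2-2\ell'^2\ge0 .$$
So $\ell$ is convex and tends to $0$. Therefore $\ell(t)/|t|\le\ell(t_0)/|t_0|$ for $t\ge t_0$. Given $\eta>0$, we make the right side less than $\eta$ by choosing first $t_0$ and then $r$. Then \eqref{split} gives $(1-o(1))\sqrt I\le(\sqrt{I_Q}+Cr)\lambda+\eta|t|$. With $\eta$ small and fixed, this shows $\lambda\sim|t|$.

It remains to improve the term $Cr\nu$ in \eqref{split}, which came from $r\|\eps\|_2$. The function $\tilde u=e^{-i|x|^2/4t}u$ has
$$E_0(\tilde u)=E_0-\frac{I'}{8t}+\frac I{8t^2}=o(1).$$
By \eqref{stab}, $|u|=|\tilde u|$ is within $o(\lambda)$ in $L^2$ of a soliton $\lambda'^{-2}Q((x-z')/\lambda')$. Comparison with $|R|$ gives $\lambda'/\lambda\to1$ and $|z'-z|=o(\lambda)$. So \eqref{split} holds with $o(\lambda)$ in place of $Cr\nu$, for each fixed $r$. Since $\eta$ is arbitrary, the claim follows.

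\smallskip
{\it Case $\sigma>2$.} Let $0\le\chi\le1$ be smooth, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Let $\psi$ be smooth and convex, equal to $|x|^2$ for $|x|\le2$, with bounded derivatives of all positive orders. Put
$$\ell=\|x\chi u\|_2,\qquad J=\frac d{dt}\int\psi|u|^2,\qquad p=\frac J{2\ell}.$$
Since $\nu=o(\lambda)$, \eqref{Ibasic} gives $\ell=(\sqrt{I_Q}+o(1))\lambda$. Next, $\int_{|x|\ge1}(|u|^2+|u||\nabla u|)\lesssim\nu^2/\lambda$, and this is both $o(E_0)$ and $o(\ell\sqrt{E_0})$. Hence $(\ell^2)'$ and $4D(\chi u)$ are both equal to $J+o(\ell\sqrt{E_0})$. Estimating the potential energy as for \eqref{extvir}, we also get
\begin{equation}\label{loc}
E_0(\chi u)\le E_0-\tfrac12\|\nabla u\|_{L^2(|x|\ge2)}^2+o(E_0).
\end{equation}
With \eqref{Banica} for $\chi u$, these facts give
$$\ell'=p+o(\sqrt{E_0}),\qquad p^2\le8E_0(\chi u)+o(E_0)\le(8+o(1))E_0 .$$
Apply \eqref{extvir} to $|x|^2-\psi$, and use \eqref{Ipp} and \eqref{loc}. We find
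$$J'\ge I''-8\|\nabla u\|_{L^2(|x|\ge2)}^2-C\nu^2\ge16E_0(\chi u)+(8(\sigma-2)-o(1))E_0 .$$
Consequently
$$p'=\frac{J'}{2\ell}-\frac{p\ell'}\ell\ge(4(\sigma-2)-o(1))\frac{E_0}\ell .$$
The function $g=\sqrt{8\omega}\,(\ell/\sqrt{I_Q})^{\sigma/2-1}$ equals $(1+o(1))\sqrt{8E_0}$ and satisfies $|g'|\le(4(\sigma-2)+o(1))E_0/\ell$. Thus $p'\ge(1-o(1))|g'|$. Both $p$ and $g$ tend to $0$, so $-p\ge(1-o(1))g$. Therefore $-\ell'\ge(1-o(1))\sqrt{8E_0}$. Integrating and using \eqref{virial}, we get $\ell\ge(1-o(1))\sqrt I$.
\end{proof}

\begin{prop}\label{law}
For each $t$ near $0$ there is $\bp=(\lambda,b,\gamma,z,\xi)$ such that $\lambda\to0$, $b=(\beta+o(1))\nu$ and $\|\cT_\bp^{-1}u(t)-Q\|_Y=o(\nu)$.
\end{prop}

\begin{proof}
By Lemma \ref{sat}, $I''=(8\sigma\omega+o(1))(I/I_Q)^{\sigma/2-1}$, and $I'\to0$ by \eqref{virial}. Multiplying by $I'<0$ and integrating, we get $I'^2=(32+o(1))E_0I$. Let $\alpha=I'/(8I)$ and $\tilde u=e^{-i\alpha|x|^2}u$. Then
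$$E_0(\tilde u)=E_0-\frac{I'^2}{32I}=o(E_0),\qquad\|\nabla\tilde u\|_2^2=\|\nabla u\|_2^2+O(E_0).$$
By \eqref{stab}, $\tilde u=\cT_{(\lambda',0,\gamma',z',0)}v$ with $\lambda'/\lambda\to1$ and $\|v-Q\|_{H^1}=o(\nu)$. Expanding $\alpha|x|^2$ around $z'$ gives $u=\cT_\bp v$ with scale $\lambda'$, $\xi=2\alpha z'$ and
$$b=-4\alpha\lambda'^2=(1+o(1))\lambda^2\sqrt{8E_0/I}=(\beta+o(1))\nu .\qedhere$$
\end{proof}

\subsection{Convergence to all orders}
From now on the parameters are those of Proposition \ref{law}. We adjust them so that
\begin{equation}\label{fine}
u=\cT_\bp(\cQ(\lambda,b)+w),\qquad\la w,\psi\ra=0\quad\mbox{for }\psi\in\cZ\setminus\{Q\}.
\end{equation}
To do so, replace $\cT_\bp$ by $\cT_\bp\cT_{\mathbf g}$, where $\mathbf g$ is within a small multiple of $\nu$ of the identity. At the identity, the eleven conditions hold up to $o(\nu)$. Their Jacobian in $\mathbf g$ is, up to $O(\nu)$ and constant factors, the matrix of scalar products of
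\begin{equation}\label{gens}
\Lambda Q,\quad i|y|^2Q,\quad iQ,\quad\nabla Q,\quad iyQ
\end{equation}
with $\cZ\setminus\{Q\}$. This matrix is invertible by \eqref{alg}. So there is a unique solution $\mathbf g$, and it lies within $o(\nu)$ of the identity.

Two choices in Proposition \ref{law} differ by a group element within $o(\nu)$ of the identity, so they lead to the same decomposition. By the implicit function theorem, the new parameters are $C^1$ in $t$. We still have $b=(\beta+o(1))\nu$ and $\|w\|_Y=o(\nu)$.

\begin{lemma}\label{allorders}
We have $s\to\infty$, $\nu\sim s^{-1}$ and $\|w\|_2+|m|\lesssim s^{1-n}$.
\end{lemma}

\begin{proof}
Both $u$ and $\cQ$ have mass $M$. Hence $2\la w,\cQ\ra=-\|w\|_2^2$, and $\la w,Q\ra=o(\nu)\|w\|_2$. By Lemma \ref{form}, $\fq(w)\sim\|w\|_2^2$. By \eqref{pert}, $\|\cN(w)\|_2=o(\nu)\|w\|_2$.

Differentiate the conditions \eqref{fine}, using \eqref{weq}. By \eqref{alg}, the terms $\la w,L(i\psi)\ra$ vanish or equal $2\la w,Q\ra$. Up to $O(\nu|m|+\nu^n)$, the function $i\Psi_m$ is
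$$m_1\Lambda Q+\tfrac i4m_2|y|^2Q-im_3Q+m_4\cdot\nabla Q-im_5\cdot yQ .$$
Inverting the same matrix as for \eqref{gens}, we get
$$|m|\le o(\nu)\|w\|_2+C\nu^n .$$
In particular $\nu_s=-(\frac12\sigma\beta+o(1))\nu^2$. So $s\to\infty$ and $\nu\sim s^{-1}$.

Now \eqref{basic}, with $\mathcal B=\mathcal V+\cM$, gives for large $s$
$$|\partial_s\fq(w)|\le s^{-1}\fq(w)+Cs^{-n}\fq(w)^{1/2}.$$
Thus $\partial_s(s\,\fq(w))^{1/2}\ge-Cs^{1/2-n}$. Since $s\,\fq(w)\to0$, integration from infinity yields $\fq(w)^{1/2}\lesssim s^{1-n}$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{th2}}
Both $\lambda$ and $|t|$ are comparable to negative powers of $s$ that do not depend on $n$. By Lemma \ref{allorders},
$$\partial_s\cE(\lambda,b)=\cD\cE+(m_1\lambda\partial_\lambda+m_2\partial_b)\cE=O(s^{C-n}).$$
So $\cE=E'+O(s^{C-n})$ for some $E'$. If $\sigma\ge2$, then $E'=E$ by \eqref{cE}. If $\sigma<2$, then $E'$ is admissible with the same $\sigma$, $\omega$ and $\cQ$. In either case \eqref{cE} gives $b=B_{E'}(\lambda)+O(s^{C-n})$. As $\lambda\lambda_t=m_1-b$, it follows that
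$$\int_0^{\lambda(t)}\frac{\mu\,d\mu}{B_{E'}(\mu)}=|t|\big(1+O(s^{C-n})\big).$$
Hence $\lambda$ and $b$ agree with the parameters \eqref{traj} of $U_{E'}$ up to $O(s^{C-n})$.

Next, $\xi_t$ and $z_t-2\xi$ are $O(s^{C-n})$. After a Galilean boost and a translation, which change neither $w$ nor $m$, we have $|\xi|+|z|\lesssim s^{C-n}$. Then $\gamma_t=\lambda^{-2}+O(s^{C-n})$. After a phase rotation, $\gamma$ also agrees with the phase of $U_{E'}$ up to $O(s^{C-n})$.

The transformed solution $\tilde u$ therefore satisfies $\|\tilde u-U_{E'}\|_2\lesssim s^{C-n}$. In the frame of $U_{E'}$, its remainder is $o(s^{-1})$ in $Y$. Lemma \ref{grad} gives $\|\tilde u-U_{E'}\|_{H^1}\lesssim s^{C-n}$. For $n$ large, Proposition \ref{exist} shows that $\tilde u=S_{E'}$. Both $u$ and $S_{E'}$ have zero momentum, so the boost was trivial and $E'=E$. This proves Theorem \ref{th2}. $\blacksquare$

\section{Control of the radiation}\label{sec4}

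We prove Proposition \ref{rad}. Thus $\sigma=k<2$, $c=\sigma/100$, and \eqref{S} holds. By \eqref{mod} and \eqref{E0},
\begin{equation}\label{mod2}
\|\eps\|_2+\lambda\|\nabla\eps\|_2+|\lambda\lambda_t|+|\lambda z_t|+|\lambda^2\gamma_t-1|\lesssim\nu .
\end{equation}
We work on $[t_0,0)$, where $|t_0|\le1$ and $\delta=\sup_{[t_0,0)}\lambda^{\sigma/4}$ is small. Implicit constants do not depend on $t_0$. Put $d=d(t,x)=|x-z(t)|$ and
$$\frac2q=1-\frac c8,\qquad\frac1p=\frac14+\frac c{32},\qquad\frac1{p_1}=\frac12-\frac c{16},\qquad\frac1{p_0}=1-\frac c{16}.$$
Then $(q,p)$ is a non-endpoint Strichartz pair, and $1/p'=1/p+1/p_1$. Let $X(T)$ be the space $L^\infty_tL^2_x\cap L^q_tL^p_x$ over $[t_0,T]$. By \eqref{mod2} and Sobolev's inequality, $\|\eps\|_{L^2\cap L^{p_1}}\lesssim\delta$. The Littlewood--Paley projections $P_N$, $N\in2^{\mathbb Z}$, have symbols supported in $N/2\le|\xi|\le2N$.

\subsection{A pointwise bound from the blowup time}
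The first estimate needs no information about the path $z(t)$.

\begin{lemma}\label{future}
We have $\|F(u)\|_{L^1(d\le1)}\lesssim1$. For $t_0\le t<T<0$ and $N\ge1$,
$$\|e^{i(t-T)\Delta}P_N\eps(T)\|_\infty\lesssim N^{(c-\sigma)/2}(T-t)^{-1}.$$
\end{lemma}

\begin{proof}
We have $|\Phi_\lambda|\lesssim|y|^{-2}$. By the Hardy--Littlewood--Sobolev inequality, $(\Phi_\lambda*(f_1f_2))f_3$ is bounded in $L^{p_0}$ when any one factor is in $L^2$ and the other two are in $L^{2p_0}$. So this expression maps $(H^1)^3$ to $W^{1,p_0}$. Now
$$G_0:=(i\partial_t+\Delta)\eps=-\big(F(u)-F(R)\big)-(W*|R|^2)R-\lambda^{-2}\cT_{(\lambda,0,\gamma,z,0)}(\cM Q).$$
By \eqref{mod2} and scaling, each of the three terms $g$ on the right satisfies $\|g\|_{p_0}+\lambda\|\nabla g\|_{p_0}\lesssim\nu\lambda^{-c/4}$. Since $\|F(R)\|_1\lesssim1$, the first claim follows. Moreover,
$$\|P_NG_0\|_{p_0}\lesssim\lambda^{\sigma/2-c/4}\min(1,(N\lambda)^{-1})\lesssim N^{c/4-\sigma/2}.$$
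As $\eps\to0$ in $L^2$, we have $e^{i(t-T)\Delta}P_N\eps(T)=i\int_T^0e^{i(t-t')\Delta}P_NG_0(t')\,dt'$. By the dispersive estimate from $L^{p_0}$ to $L^{p_0'}$ and Bernstein's inequality, the integrand is $O(N^{(c-\sigma)/2}(t'-t)^{-2})$ in $L^\infty$.
\end{proof}

\subsection{Regularity away from a slow path}

\begin{lemma}\label{slow}
If $\delta$ is small enough, there is $H_0$ with the following property. Let $t_1\in(t_0,0)$ and $H\ge H_0$, and suppose that
\begin{equation}\label{holder}
|z(t)-z(t')|\le|t-t'|^{1/2}+H|t-t'|\qquad\mbox{for }t,t'\in[t_0,t_1].
\end{equation}
Let $N_*\ge H^{1+c}$, $\varrho\ge N_*^{c-1}$ and $t\in[t_0,t_1)$. Let $\chi$ be supported in $\{d(t,\cdot)\ge\varrho\}$, with $|\nabla^j\chi|\lesssim_j\varrho^{-j}$ for all $j\ge0$. Then, uniformly in $t_1$ and $H$,
$$\sum_{N\ge4N_*}N^2\|P_N(\chi u(t))\|_2^2\lesssim\|u(t_0)\|_{H^1}^2+\frac{N_*^{4c-\sigma}}{t_1-t}.$$
\end{lemma}

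\begin{proof}
For $0<\mu\le1$ and $0<\tau\le t_1-t_0$ put
$$A_N(\mu,\tau)=\|\one_{d\ge\mu N^{c-1}}P_Nu\|_{X(t_1-\tau)},\qquad A(\mu,\tau)^2=\sum_{N\ge\mu N_*}N^2A_N(\mu,\tau)^2 .$$
Since $F(u)\in L^1([t_0,t_1];H^1)$, Strichartz estimates show that $A$ is a bounded function of $(\mu,\tau)$. We shall prove that, for $N\ge\max(\mu N_*,\mu^{-2/c})$,
\begin{equation}\label{rec}
\begin{aligned}
A_N(\mu,\tau)&\lesssim N^{-1+2c-\sigma/2}\tau^{-1/2}+\Theta_N,\\
\Theta_N&=\|P_Nu(t_0)\|_2+N^{-2}+(\delta+H^{-c/8})\sum_{N'\ge N/16}A_{N'}(2^{-12}\mu,\tau/2).
\end{aligned}
\end{equation}

We first show that \eqref{rec} suffices. For $N\le\mu^{-2/c}$, Bernstein's inequality gives $A_N\lesssim1+N$. Summing over $N$, we obtain
$$A(\mu,\tau)\le C\mu^{-4/c}\big(\|u(t_0)\|_{H^1}+N_*^{2c-\sigma/2}\tau^{-1/2}\big)+C(\delta+H^{-c/8})A(2^{-12}\mu,\tau/2).$$
Choose $\delta$ and $H_0$ so that $C(\delta+H_0^{-c/8})2^{48/c+1}\le\frac12$, and iterate. This gives
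$$A(1,\tau)\lesssim\|u(t_0)\|_{H^1}+N_*^{2c-\sigma/2}\tau^{-1/2}.$$
For $N\ge4N_*$ we have $N\varrho\ge N^c$, so $\|P_{>N/16}\chi\|_\infty\lesssim N^{-2}$. Hence
$$\|P_N(\chi u(t))\|_2\lesssim\sum_{N/4\le N'\le4N}A_{N'}(1,t_1-t)+N^{-2},$$
and the lemma follows.

To prove \eqref{rec}, fix $N$, $\mu$, $\tau$ and put
$$r=\mu N^{c-1}/100,\qquad T=t_1-\tau,\qquad T'=t_1-\tau/2 .$$
The assumptions on $N$ give $Nr\ge N^{c/2}/100$ and $N^{1+c/2}\ge H^{1+c}$. So for $H_0$ large, \eqref{holder} implies
\begin{equation}\label{slowpath}
|z(t)-z(t')|\le r+N|t-t'|/20 .
\end{equation}
We call a function \emph{negligible} if it is $O(N^{-j})$ in $L^\infty_t(L^2_x\cap L^\infty_x)$ for every $j$. Note that any power of $N$ is dominated by a power of $Nr$.

\smallskip
{\it Step 1: Local smoothing along the path.}
Let $\Pi$ be a Fourier multiplier with symbol $\pi_0(\xi/N)$, where $\pi_0\in C_c^\infty(\{|\xi|>1/8\})$. We claim that, for $r'\ge r$,
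\begin{equation}\label{smooth}
\begin{aligned}
\|\one_{d\le r'}e^{it\Delta}\Pi f\|_{L^2([t_0,t_1]\times\R^4)}&\lesssim(r'/N)^{1/2}\|f\|_2,\\
\Big\|\int_{t_0}^te^{i(t-t')\Delta}\Pi(\one_{d\le r'}g)\,dt'\Big\|_{X(t_1)}&\lesssim(r'/N)^{1/2}\|g\|_{L^2_{t,x}}.
\end{aligned}
\end{equation}
Consider the operator $\one_{d(t)\le r'}e^{i(t-t')\Delta}\Pi\Pi^*\one_{d(t')\le r'}$ on $L^2$. Its norm is $O(1)$. If $N|t-t'|\ge100r'$, then \eqref{slowpath} and nonstationary phase bound its kernel by $CN^4(N^2|t-t'|)^{-6}$. As $Nr'\ge1$, its norm is then $O((r'/(N|t-t'|))^6)$. Schur's test and the $TT^*$ argument give the first estimate. The second follows by duality, Strichartz estimates and the Christ--Kiselev lemma \cite{CK}, which applies since $q>2$.

\smallskip
{\it Step 2: The nonlinearity.}
Write $u_{\rm lo}=P_{\le N/32}u$ and $u_{\rm hi}=u-u_{\rm lo}$. Split $\Phi=\Phi_1+\Phi_2$ by a smooth cutoff at scale $r$, with $\Phi_1$ supported in $|x|\le r/2$ and $\Phi_2$ in $|x|\ge r/4$. Put
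$$G=F(u)-(\Phi_2*|u|^2)u_{\rm lo}-(\Phi_1*|u_{\rm lo}|^2)u_{\rm lo}.$$
The last term is annihilated by $P_N$. In the middle term only $P_{>N/8}\Phi_2$ contributes to the frequencies $|\xi|\ge N/2$, and \eqref{S} gives $\|P_{>N/8}\Phi_2\|_\infty\lesssim_jr^{-2}(Nr)^{-j}$. So $P_N(F(u)-G)$ is negligible. Both subtracted terms are $O(N^2)$ in $L^2$. By Lemma \ref{future},
\begin{equation}\label{near}
G_{\rm near}:=\one_{d<r}G\quad\mbox{satisfies}\quad\|G_{\rm near}\|_{L^\infty_tL^1_x}\lesssim N^2 .
\end{equation}

Now let $w=\one_{d\ge r/2}|u_{\rm hi}|$ and $e=|\eps|+|P_{\le N/32}\eps|$. Then
$$\|w\|_{X(T')}\le\sum_{N'\ge N/16}A_{N'}(2^{-12}\mu,\tau/2),\qquad\|e\|_{L^2\cap L^{p_1}}\lesssim\delta .$$
We have $|R|\lesssim d^{-2}$, and the maximal function of $d^{-2}$ is $O(d^{-2})$. So $|u|+|u_{\rm lo}|\lesssim d^{-2}+e$. Newton's theorem gives $|x|^{-2}*|R|^2\lesssim d^{-2}$. Also
$$|G|\le(|\Phi|*|u|^2)|u_{\rm hi}|+\big(|\Phi_1|*((|u|+|u_{\rm lo}|)|u_{\rm hi}|)\big)|u_{\rm lo}| .$$
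Let $\mathcal A$ be convolution with $r^{-2}|\Phi_1|$, whose $L^1$ norm is $O(1)$. On the set $d\ge r$ we obtain
$$|G|\lesssim d^{-2}(w+\mathcal Aw)+\Big[\mathcal A(ew)+e\,\mathcal Aw+(|x|^{-2}*e^2)w+e\,(|x|^{-2}*(ew))\Big].$$
Split $\one_{d\ge r}G$ accordingly into two parts. By the H\"older and Hardy--Littlewood--Sobolev inequalities, the bracket is $O(\delta\|w\|_p)$ in $L^{p'}_x$. It is therefore $O(\delta\|w\|_{X(T')})$ in $L^{q'}_tL^{p'}_x$. For the other part we use \eqref{smooth} on dyadic shells $d\sim r'\ge r$. On such a shell its $L^2_{t,x}$ norm is $O(r'^{-2+2/q}\|w\|_{X(T')})$, and
$$\sum_{r'\ge r}(r'/N)^{1/2}r'^{-2+2/q}\lesssim(Nr)^{-1/2}r^{-c/8}\lesssim N^{-c/8}\le H^{-c/8}.$$

Write $P_N$ as a sum of a fixed number of multipliers $\Pi$. Each has a symbol $\pi_0(\xi/N)$, obtained by cutting off that of $P_N$ smoothly, with $\pi_0$ supported in a ball $|\xi-\xi_0|\le1/100$, where $\frac12\le|\xi_0|\le2$. It suffices to treat one of them. By Duhamel's formula and the estimates above,
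\begin{equation}\label{vf}
\Pi u=v+f,\qquad\|v\|_{X(T')}\lesssim\Theta_N,\qquad f(t)=i\int_{t_0}^te^{i(t-t')\Delta}\Pi G_{\rm near}(t')\,dt' .
\end{equation}
We are left with the wave $f$ emitted near the soliton.

\smallskip
{\it Step 3: Location of the emitted wave.}
Let $g_0$ be supported in $|x-z(t')|\le r$, with $\|g_0\|_1\lesssim N^2$, and let $h=t-t'$. If $|y-2Nh\xi_0|\ge N|h|/20$, then nonstationary phase bounds the kernel of $e^{ih\Delta}\Pi$ at $y$ by $C_jN^4\la N(y-2Nh\xi_0)\ra^{-j}$. By \eqref{slowpath}, $e^{ih\Delta}\Pi g_0$ and its gradient are thus negligible outside the ball
$$|x-z(t)-2Nh\xi_0|\le3r+N|h|/10 .$$
Put $\zeta=(x-z(t))\cdot\xi_0/|\xi_0|$. If $h\le0$, this ball lies in $\{\zeta\le3r\}$. If $h\ge0$, it lies in $\{d\le5\zeta+18r\}$. In view of \eqref{near},
\begin{equation}\label{cone}
f\mbox{ and }\nabla f\mbox{ are negligible on }\{d>5\zeta+18r\}.
\end{equation}

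Consider the free wave $g(t)=e^{i(t-T')\Delta}(\Pi\eps(T')-v(T'))$. For $t\le T'$,
$$g(t)-f(t)=i\int_t^{T'}e^{i(t-t')\Delta}\Pi G_{\rm near}(t')\,dt'-e^{i(t-T')\Delta}\Pi R(T').$$
If $N\lambda(T')\ge(Nr)^{1/2}$, the last term is negligible, since $Q$ is a Schwartz function. Otherwise $\lambda(T')\le r(Nr)^{-1/2}$, and up to a negligible error we may replace $R(T')$ by $\one_{d\le r}R(T')$. All remaining terms have $h\le0$. Hence
\begin{equation}\label{out}
g-f\mbox{ and }\nabla(g-f)\mbox{ are negligible on }\{\zeta\ge4r\}.
\end{equation}

\smallskip
{\it Step 4: Size of the emitted wave.}
Let $\tilde z$ be a piecewise linear interpolant of $z$, with mesh comparable to and at most $r/N$; take $\tilde z$ constant if $t_1-t_0<r/N$. By \eqref{slowpath}, $|\tilde z-z|\le2r$ and $|\tilde z_t|\lesssim N$. Let $\chi_1$ be a smooth function of $(x-\tilde z(t))\cdot\xi_0/(r|\xi_0|)$, equal to $0$ when this variable is at most $6$ and to $1$ when it is at least $7$.

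On the support of $\chi_1$ we have $\zeta\ge4r$, so $\chi_1\Pi G_{\rm near}$ is negligible. Where $\chi_1\ne1$ we have $\zeta\le9r$. So by \eqref{cone}, $f$ and $\nabla f$ are negligible on $\{\chi_1\ne1,\ d\ge100r\}$. Using \eqref{out}, we conclude that up to negligible errors
$$\one_{d\ge100r}f=\one_{d\ge100r}\chi_1f,\qquad(i\partial_t+\Delta)(\chi_1f)=\one_{d\le100r}[i\partial_t+\Delta,\chi_1]g .$$
Moreover, $\chi_1$ is smooth at scale $r$. So up to a negligible error $\chi_1f=\tilde\Pi(\chi_1f)$, for a multiplier $\tilde\Pi$ as in Step 1. The commutator is bounded by $C(N/r)(|g|+|\nabla g|/N)$, and $f(t_0)=0$. By \eqref{smooth},
$$\|\one_{d\ge100r}f\|_{X(T)}\lesssim(N/r)^{1/2}\big\|\one_{d\le100r}(|g|+|\nabla g|/N)\big\|_{L^2([t_0,T]\times\R^4)}+N^{-2}.$$
By \eqref{smooth} and \eqref{vf}, the part of $g$ that comes from $v(T')$ contributes $O(\Theta_N)$. By Lemma \ref{future}, the part that comes from $\eps(T')$ contributes at most
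$$C(N/r)^{1/2}\,r^2\,N^{(c-\sigma)/2}\tau^{-1/2}\lesssim N^{-1+2c-\sigma/2}\tau^{-1/2}.$$
Together with \eqref{vf}, this proves \eqref{rec}.
\end{proof}

\subsection{Proof of Proposition \ref{rad}}
Fix $t_0$ with $\delta$ small. Let $C_0=\|u(t_0)\|_{H^1}^2$, and let $H_1\ge H_0$ be large in terms of $C_0$. Given $t_1\in(t_0,0)$, let $H$ be the least number $\ge H_1$ for which \eqref{holder} holds. It exists because $z$ is $C^1$. Take $t<t'$ in $[t_0,t_1]$, and put
$$h=t'-t,\qquad\varrho=h^{1/2}+Hh,\qquad\eta=\delta^{1/4}.$$
We claim that $|z(t')-z(t)|\le\varrho/2$. Note that $h\le\varrho^2$.

Suppose first that $\lambda\ge\eta\varrho$ somewhere on $[t,t']$. Since $|(\lambda^2)_t|\lesssim\delta$, we have $\lambda\ge\eta\varrho/2$ on the whole interval. Then \eqref{mod2} gives $|z(t')-z(t)|\lesssim\delta h/(\eta\varrho)\le\eta^3\varrho$, and the claim follows.

Suppose now that $\lambda\le\eta\varrho$ on $[t,t']$. Use \eqref{center} with $\varphi=\varrho\,\varphi_0((x-z(t))/\varrho)$, where $\varphi_0(y)=y$ for $|y|\le4$. On $[t,t']$ we have $|z-z(t)|\le\varrho$, and therefore
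$$\int\varphi|u|^2=M(z-z(t))+O(\eta\varrho).$$
Let $\chi$ be a smooth cutoff equal to $0$ for $|x-z(t)|\le2\varrho$ and to $1$ for $|x-z(t)|\ge3\varrho$. On the right side of \eqref{center} we may replace $u$ by $\chi u$. Multiplication by $\nabla\varphi-{\rm Id}$ is bounded on $\dot H^{1/2}$, uniformly in $\varrho$. Hence
\begin{equation}\label{displ}
|z(t')-z(t)|\lesssim\eta\varrho+\int_t^{t'}\sum_NN\|P_N(\chi u)\|_2^2\,dt'' .
\end{equation}
Take $N_*=(\varrho/h)^{1+2c}$. Since $\varrho/h\ge\max(H,1/\varrho)$,
$$N_*\ge H^{1+c},\qquad N_*^{c-1}\le\varrho,\qquad N_*^{1-\sigma/2}\le\varrho/h .$$

For the low frequencies, interpolation between $L^2$ and $\dot H^1$ gives $\|\chi R\|_{\dot H^{1/2}}^2\lesssim\eta/\varrho$ and $\|\chi\eps\|_{\dot H^{\sigma/4}}^2\lesssim\nu^2\lambda^{-\sigma/2}\le\delta$. So the terms $N<4N_*$ contribute to \eqref{displ} at most
$$Ch\big(\eta/\varrho+\delta N_*^{1-\sigma/2}\big)\lesssim\eta\varrho .$$
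For $N\ge4N_*$, Lemma \ref{slow} and conservation of mass give
$$\int_t^{t'}N\|P_N(\chi u)\|_2^2\,dt''\lesssim C_0\int_0^1\min\Big(N,\frac1{N\tau}\Big)d\tau\lesssim C_0\frac{\log N}N .$$
The sum of these terms is at most $CC_0(\varrho/h)^{-1-c}\le CC_0H^{-c}\varrho$. This proves the claim, if $\delta$ is small and $H_1$ is large.

The claim shows that \eqref{holder} holds with $H/2$ in place of $H$. Hence $H=H_1$ for every $t_1$, and $z$ is bounded. Finally, let $t_1\nearrow0$ in Lemma \ref{slow}, with $\chi=1$ on $\{d\ge2\varrho\}$. The frequencies $N<4N_*$ contribute $O(N_*\|\chi u\|_2)$ to $\|\nabla(\chi u)\|_2$. This proves Proposition \ref{rad}. $\blacksquare$

\section{Ground state and spectral properties}\label{sec5}

\subsection{Nondegeneracy and coercivity}
We use the following facts from \cite[Theorem 4]{KLR} and \cite[Lemmas 2.2, 2.5 and 2.6]{GSW}. The operators $L_\pm$ are self-adjoint with domain $H^2$ and essential spectrum $[1,\infty)$. Their kernels are $\ker L_-=\R Q$ and $\ker L_+={\rm span}\{\partial_jQ\}$. For a large constant $C_1$, the operators
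\begin{align*}
A_+&=L_++C_1\Big(\la\cdot,Q\ra Q+\la\cdot,|y|^2Q\ra|y|^2Q+\sum_j\la\cdot,y_jQ\ra y_jQ\Big),\\
A_-&=L_-+C_1\la\cdot,\rho\ra\rho
\end{align*}
satisfy
\begin{equation}\label{coer}
\la A_\pm f,f\ra\sim\|f\|_{H^1}^2\qquad\mbox{for all real }f\in H^1 .
\end{equation}

The function $Q$ is Schwartz, and $V_Q=|y|^{-2}*Q^2$ and all its derivatives are $O(\la y\ra^{-2})$. If $f\in L^2$ and $L_\pm f=g$ is Schwartz, then $(1-\Delta)f$ is the sum of $g$, $V_Qf$ and, for $L_+$, a term containing the factor $Q$. Iterating this relation gains decay and regularity at each step. So $L_+^{-1}$ is continuous on radial Schwartz functions, and $L_-^{-1}$ is continuous on those orthogonal to $Q$. In particular $\rho$ is Schwartz.

\subsection{Proof of Lemma \ref{form}}
The form $\fq$ is the number of quasi-particles in Bogoliubov's diagonalization of $L$. We construct it from the integral formula for the geometric mean of two positive operators, a notion due to \cite{PW}. For $\tau>0$ put
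$$R_\pm=(A_\mp+\tau^2A_\pm^{-1})^{-1},\qquad G_\pm=\frac2\pi\int_0^\infty R_\pm\,d\tau .$$
By \eqref{coer} and the monotonicity of the inverse, $R_\pm$ is comparable as a quadratic form to $(A_0+\tau^2A_0^{-1})^{-1}$, where $A_0=1-\Delta$. Since $\frac2\pi\int_0^\infty(x+\tau^2/x)^{-1}d\tau=1$ for $x>0$, the integrals converge weakly, and $\la G_\pm f,f\ra\sim\|f\|_2^2$. On $H^2$, both $R_+A_-$ and $A_+R_-$ are equal to $(1+\tau^2A_-^{-1}A_+^{-1})^{-1}$. Therefore
\begin{equation}\label{inter}
\la G_+f,A_-g\ra=\la A_+f,G_-g\ra\qquad\mbox{for real }f,g\in H^2 .
\end{equation}

We next show that $G_\pm-1$ maps $L^2$ to $\Sigma^2$. By symmetry, consider $G_+$. Subtracting $(A_-+\tau^2A_-^{-1})^{-1}$ from $R_+$ and using the resolvent identity, we get
\begin{equation}\label{Gminus}
G_+-1=\frac2\pi\int_0^\infty\tau^2(A_-^2+\tau^2)^{-1}\,(A_+-A_-)\,A_+^{-1}R_+\,d\tau .
\end{equation}
We bound the three factors from right to left.

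First, $\|R_+\|\lesssim\la\tau\ra^{-1}$ and $\tau^2\|A_+^{-1/2}R_+f\|_2^2\le\la R_+f,f\ra$. Hence $\|A_+^{-1}R_+\|\lesssim\la\tau\ra^{-3/2}$ on $L^2$.

Second, $A_+-A_-$ is the sum of $-2Q(|y|^{-2}*(Q\,\cdot))$ and a finite rank operator with Schwartz kernel. It maps $L^2$ to $\Sigma^2$, because $|y|^{-2}*$ is a multiple of $(-\Delta)^{-1}$.

Third, for $A=A_\pm$ the operators $\tau(A\pm i\tau)^{-1}$ are bounded on $\Sigma^2$, uniformly in $\tau$. The bound in $H^2$ holds because they commute with $A$. If $f=(A\pm i\tau)^{-1}g$, then $(A_0\pm i\tau)f=g+(A_0-A)f$, and $\|\la y\ra^2(A_0-A)f\|_2\lesssim\|f\|_2\lesssim\|g\|_2$. The weighted bound follows, since the symbol $\tau/(1+|\xi|^2\pm i\tau)$ has uniformly bounded derivatives.

So \eqref{Gminus} converges in norm as an operator from $L^2$ to $\Sigma^2$.

By \eqref{alg}, the matrix $(\la i\psi,\psi'\ra)_{\psi,\psi'\in\cZ}$ is invertible. Thus $L^2={\rm span}_\R(i\cZ)\oplus\cZ^\perp$, and both summands are invariant under $iL$. The projection $\mathcal P$ onto $\cZ^\perp$ therefore commutes with $iL$, and $1-\mathcal P$ has finite rank and a Schwartz kernel. Define
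$$\mathcal G(f+ig)=G_+f+iG_-g,\qquad1+K=\mathcal P^*\mathcal G\mathcal P .$$
Then $K$ maps $L^2$ to $\Sigma^2$, $(1+K)(iQ)=0$, and $\fq(w)\sim\|\mathcal Pw\|_2^2$. This gives the stated lower bound for $\fq$. If $w\in H^2$ and $\mathcal Pw=f+ig$, then $L_+f=A_+f$ and $L_-g=A_-g$. By \eqref{inter},
$$\la iLw,(1+K)w\ra=\la A_+f,G_-g\ra-\la A_-g,G_+f\ra=0 .$$
The identity extends to $H^1$ by density. $\blacksquare$

\section{Construction and properties of $\cQ$}\label{sec6}

We prove Proposition \ref{profile}.

\subsection{Construction of $\cQ$}
No smoothness of $W$ is needed here, because derivatives in $\lambda$ can be moved onto the density. Indeed, for a Schwartz function $f$, a change of variables gives
$$(\lambda\partial_\lambda)^j(W_\lambda*f)(y)=\int W_\lambda(x)\,(-2-x\cdot\nabla_x)^j[f(y-x)]\,dx .$$
By \eqref{Wl}, this function and its derivatives in $y$ are bounded by $\nu^2$ times a polynomial. So if $f_i\in\cO_{n_i}$, then
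$$(W_\lambda*(f_1f_2))f_3\in\cO_{n_1+n_2+n_3+2},\qquad(|y|^{-2}*(f_1f_2))f_3\in\cO_{n_1+n_2+n_3}.$$
Also, $\cD$ maps $\cO_j$ to $\cO_{j+1}$ whenever $\theta\in\cO_2$.

We argue by induction on $n$. For $n=2$ take $\cQ=Q$ and $\theta=0$. Suppose that $\cQ\in Q+\cO_2$ has mass $M$ and that $\Psi\in\cO_n$. Then $\la\Psi,i\cQ\ra=\frac12\cD\|\cQ\|_2^2=0$, and hence $\la\Psi,iQ\ra\in\cO_{n+2}$. Define
\begin{gather*}
\tilde\theta=\frac4{I_Q}\la\Psi,\Lambda Q\ra,\qquad f=L_+^{-1}\Big(\re\Psi+\frac{\tilde\theta}4|y|^2Q\Big),\\
g=L_-^{-1}\Big(\im\Psi-\frac{\la\Psi,iQ\ra}MQ\Big).
\end{gather*}
All three belong to $\cO_n$. By \eqref{alg} and the choice of $\tilde\theta$,
$$\la f,Q\ra=-\tfrac12\la L_+f,\Lambda Q\ra=0 .$$
So $\|\cQ+f+ig\|_2^2\in M+\cO_{n+2}$. Replace $\theta$ by $\theta+\tilde\theta$, and replace $\cQ$ by the positive multiple of $\cQ+f+ig$ that has mass $M$. Note that $\tilde\theta\,\partial_b\cQ\in\cO_{n+1}$. Modulo $\cO_{n+1}$, the new error is
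$$\Psi-L(f+ig)+\frac{\tilde\theta}4|y|^2Q=\frac{\la\Psi,iQ\ra}M\,iQ\in\cO_{n+2}.$$
This completes the induction. For $n\ge3$ the corrections lie in $\cO_3$.

\subsection{The energy of $\cQ$}
We have
$$\lambda^2\cE=E_0(\cQ)-\frac b2D(\cQ)+\frac{b^2}8\|y\cQ\|_2^2-\frac14[W_\lambda]_\cQ .$$
The function $Q$ is a critical point of $E_0+\frac12\|\cdot\|_2^2$ with $E_0(Q)=0$, and $\cQ$ has the same mass as $Q$. Hence $E_0(\cQ)\in\cO_4$. Since $Q$ is real, $D(\cQ)\in\cO_2$. Therefore
$$\lambda^2\cE=\tfrac18I_Qb^2-\tfrac14[W_\lambda]_Q\quad\mbox{modulo }\cO_3 .$$
In both cases (A) and (B), dominated convergence gives $\lambda^2E+\frac14[W_\lambda]_Q=(\omega+o(1))\nu^2$. This proves \eqref{cE} and shows that $\lambda^2\cE\in\cO_2$.

Finally, let the parameters evolve with $m=0$ and $z=\xi=0$. Then $U=\cT_\bp\cQ$ solves $i\partial_tU+\Delta U+F(U)=\lambda^{-2}\cT_\bp\Psi$. Consequently
$$|\cD\cE|=\lambda^2\Big|\frac d{dt}E(U)\Big|\le\|\Delta U+F(U)\|_2\|\Psi\|_2\lesssim\lambda^{-2}\nu^n .$$
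This completes the proof of Proposition \ref{profile}. $\blacksquare$

\end{document}
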